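\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\title{Hypergraphs with low independence number:\\ counterexamples to Tur\'an's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K^{(3)}_s$ be the complete $3$-uniform hypergraph on $s$ vertices. Tur\'an conjectured that the largest possible edge density of a large $K^{(3)}_s$-free $3$-uniform hypergraph is $1-4/(s-1)^2+o(1)$. We disprove this for every $s\ge 7$. We also show that, unlike in graphs, disjoint cliques do not minimize the independence number among $3$-uniform hypergraphs with $N$ vertices and large average degree $d$, even asymptotically. They are beaten by a constant factor by hypergraphs in which no four vertices span three edges.
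\end{abstract}

\section{Introduction}
All hypergraphs in this paper are $3$-uniform. A set of vertices of a hypergraph $H$ is independent if no edge lies inside it, and $\alpha(H)$ is the size of a largest such set. If $H$ has $N$ vertices and $e$ edges, then its density is $e/\binom N3$ and its average degree is $3e/N$. We write $K_s^{(3)}$ for the complete hypergraph on $s$ vertices and $K_4^{-(3)}$ for the hypergraph with four vertices and three edges.

Tur\'an~\cite{turan41} proved in 1941 that disjoint unions of cliques have the fewest edges among graphs of given order and independence number, and he raised the same problem for hypergraphs. For $s\geq 3$, let $T(N,s)$ be the least number of edges in an $N$-vertex hypergraph $H$ with $\alpha(H)<s$. Katona, Nemetz, and Simonovits~\cite{kns} showed that the limit
\[
t(s)=\lim_{N\to\infty}T(N,s)\Big/\binom N3
\]
exists. By taking complements, $1-t(s)$ is the Tur\'an density of $K_s^{(3)}$. The classical bounds are
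\begin{equation}\label{classical}
\binom{s-1}{2}^{-1}\le t(s)\le \frac{4}{(s-1)^2}.
\end{equation}
The lower bound is due to de Caen~\cite{decaen} and the upper bound to Tur\'an. For odd $s$, the upper bound comes from $(s-1)/2$ disjoint cliques of equal size. For even $s$, one clique is replaced by a three-part hypergraph, which we recall in Lemma~\ref{host}.

\begin{conj}[Tur\'an~\cite{turan61}, see \cite{keevash,sidorenko}]\label{turanconj}
For every $s\ge4$, $t(s)=4/(s-1)^2$.
\end{conj}

Erd\H{o}s~\cite{erdos} offered a prize for determining the Tur\'an density of any one complete hypergraph with more than one edge. Many different hypergraphs are known to attain the density in Conjecture~\ref{turanconj}; see \cite{kostochka} for $s=4$ and \cite{keevash} for general $s$. It is also known that Tur\'an's examples do not always give the exact value of $T(N,s)$. For instance, the twelve lines of the affine plane of order three show that $T(9,5)\le12$, while two disjoint cliques need $14$ edges. To our knowledge, all earlier improvements of this kind save only $o(N^3)$ edges (see \cite{bhs,keevash,sidorenko}). We show that the density itself can be lowered.

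\begin{thm}\label{main}
For every $s\ge7$, $t(s)<4/(s-1)^2$. Equivalently, the Tur\'an density of $K_s^{(3)}$ is greater than $1-4/(s-1)^2$.
\end{thm}

Tur\'an's problem also has a sparse form. Spencer~\cite{spencer} proved that a hypergraph with $N$ vertices and average degree $d\ge1$ satisfies
\begin{equation}\label{spencer}
\alpha(H)\ge c\,\frac{N}{d^{1/2}}
\end{equation}
for an absolute constant $c>0$. Disjoint cliques have $\alpha(H)=(\sqrt2+o(1))N/d^{1/2}$ as $d\to\infty$. Ajtai, Erd\H{o}s, Koml\'os, and Szemer\'edi~\cite{aeks} asked whether forbidding $K_4^{(3)}$ or $K_4^{-(3)}$ improves \eqref{spencer} by an unbounded factor. Cooper and Mubayi~\cite{cm} showed that it does not, by constructing $K_4^{-(3)}$-free hypergraphs with $\alpha(H)\le(\sqrt3+o(1))N/d^{1/2}$. We show that such hypergraphs can even do better than disjoint cliques.

\begin{thm}\label{sparse}
There are $K_4^{-(3)}$-free hypergraphs $H$ of arbitrarily large average degree $d$ for which $\alpha(H)<1.412\,N/d^{1/2}$, where $N$ is the number of vertices.
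\end{thm}

\noindent
Theorem~\ref{main} is proved in Section~\ref{secconstruction}. In Section~\ref{secrelated}, we show that the best constant in \eqref{spencer} for large $d$ is determined by the numbers $t(s)$, we prove Theorem~\ref{sparse}, and we obtain $t(s)<3.986/s^2$ for all large $s$.

\section{Construction for $K_7^{(3)}$ and $K_8^{(3)}$}\label{secconstruction}
We start with the disjoint union of two hypergraphs $F$ and $J$. The first has independence number at most $4$ and nearly the conjectured density. The second is one of Tur\'an's examples, with independence number $a\in\{2,3\}$. We then delete some edges of $F$, which lets an independent set take extra vertices there, and add slightly fewer edges between $F$ and $J$, which make it lose one vertex of $J$ for each extra vertex. This settles $s=7$ and $s=8$, and larger $s$ follow by adding cliques.

Fix $a\in\{2,3\}$ and an integer $k\ge2$, and put
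\[
\ell=6k-4.
\]
Let $m$ be a large integer. Implicit constants may depend on $k$.

Call a triple of vertices in a graph \emph{homogeneous} if it spans either three edges or none. The $5$-cycle is the only graph on five vertices without a homogeneous triple. So the homogeneous triples of a graph with no induced $5$-cycle form a hypergraph with independence number at most $4$. This source of bounds on $T(N,5)$ was studied by Bluskov, de Heer, and Sidorenko~\cite{bhs}, and our hypergraph $F$ is of this kind.

Define a graph $G$ whose vertices are placed in the nine cells of a $3\times3$ array, as follows.
\begin{itemize}
\item Each of the three diagonal cells $B_1,B_2,B_3$ is a clique on $(2k-2)m$ vertices.
\item Each of the other six cells is a disjoint union of $k$ cliques on $m$ vertices.
\item Vertices in different cells are adjacent if and only if their cells share a row or a column.
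\end{itemize}
Thus $G$ has $n=(12k-6)m=2(\ell+1)m$ vertices. Let $F$ be the hypergraph of homogeneous triples of $G$.

\begin{lemma}\label{grid}
We have $\alpha(F)\le4$, and $F$ has $\big(\frac13(\ell+1)^3+3k-3\big)m^3+O(m^2)$ edges.
\end{lemma}

\begin{proof}
Suppose that $C$ is an induced $5$-cycle in $G$. For every set of two, three or four vertices of $C$, some other vertex of $C$ has both a neighbor and a non-neighbor in that set. A vertex outside a cell is adjacent to all of the cell or to none of it. Hence $C$ lies in one cell or meets five different cells. The first case is impossible because each cell is a disjoint union of cliques. In the second case, every edge of $C$ runs along a row or along a column. Two consecutive edges of the same kind would create a chord, so the two kinds alternate, which is impossible on an odd cycle. Therefore $\alpha(F)\le4$.

We count the edges of $F$ by Goodman's argument~\cite{goodman}. A vertex in an off-diagonal cell has degree
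\[
(m-1)+2(2k-2)m+2km=n/2-1
\]
in $G$, and each of the $(6k-6)m$ vertices in the diagonal cells has degree
\[
(2k-2)m-1+4km=n/2+m-1.
\]
A triple that is not homogeneous has exactly two vertices which are adjacent to just one of the other two, and a homogeneous triple has no such vertex. So the number of edges of $F$ is
\begin{align*}
\binom n3-\frac12\sum_v d_G(v)\big(n-1-d_G(v)\big)
&=\frac{n^3}{24}+\frac12\sum_v\Big(d_G(v)-\frac n2\Big)^2+O(m^2)\\
&=\frac{(\ell+1)^3}{3}m^3+(3k-3)m^3+O(m^2).\qedhere
\end{align*}
\end{proof}

The next lemma records what we need from Tur\'an's examples.

\begin{lemma}\label{host}
There is a hypergraph $J$ with $a\ell m/2$ vertices and $a\ell^3m^3/12+O(m^2)$ edges, together with sets $L_i,R_i\subset V(J)$ for $i=1,2,3$, such that
\[
|L_i|=(2k-3)m,\qquad |R_i|=(4k-1)m,
\]
and the following holds. Let $S\subset\{1,2,3\}$ with $|S|\le2$. If $I$ is independent in $J$, and $|I\cap L_i|\le1$ and $I\cap R_i=\emptyset$ for all $i\in S$, then $|I|\le a-|S|$.
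\end{lemma}

\begin{proof}
Note that $(2k-3)+(4k-1)=\ell$.

For $a=2$, let $J$ be the complete hypergraph on $\ell m$ vertices, so that $\alpha(J)=2$. Since $3(2k-3)\le\ell$, we can choose pairwise disjoint sets $L_1,L_2,L_3$ of the required size. Put $R_i=V(J)\setminus L_i$. If $i\in S$, then $I\subset L_i$ and hence $|I|\le1$. If $|S|=2$, then $I$ lies in two disjoint sets, so it is empty.

For $a=3$, take disjoint sets $V_1,V_2,V_3$ of size $\ell m/2$, with indices modulo $3$. The edges of $J$ are the triples inside some $V_i$ and the triples with two vertices in some $V_i$ and one in $V_{i+1}$. There are $3(\frac16+\frac12)(\ell m/2)^3+O(m^2)=\ell^3m^3/4+O(m^2)$ of them. Since $2k-3\le\ell/2$, we can choose $L_i\subset V_i$ of the required size. Put $R_i=(V_i\cup V_{i+1})\setminus L_i$.

An independent set $I$ has at most two vertices in each part. If it has two in $V_i$, then it has none in $V_{i+1}$ and at most one in $V_{i-1}$. Thus $|I|\le3$. If $i\in S$, then $I$ misses $V_{i+1}$ and has at most one vertex in $V_i$. It can have two vertices in $V_{i-1}$ only if it misses $V_i$, so $|I|\le2$. Finally, if $|S|=2$, then $S=\{i,i+1\}$ for some $i$. In this case $I$ also misses $V_{i+2}$, so $|I|\le1$.
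\end{proof}

We now join $F$ to $J$. Split each diagonal cell as $B_i=P_i\cup Q_i$, where
\[
|P_i|=m,\qquad |Q_i|=(2k-3)m.
\]
Let $W_i$ be the union of the four off-diagonal cells in row $i$ or column $i$, so that $|W_i|=4km$. The hypergraph $H$ is obtained from the disjoint union of $F$ and $J$ by making the following changes for each $i\in\{1,2,3\}$ and each $p\in P_i$:
\begin{align*}
\text{delete}\quad&\{pqq': q,q'\in Q_i,\ q\ne q'\}\ \cup\ \{pqw: q\in Q_i,\ w\in W_i\},\\
\text{add}\quad&\{pxx': x,x'\in L_i,\ x\ne x'\}\ \cup\ \{pqr: q\in Q_i,\ r\in R_i\}.
\end{align*}
Every deleted triple is a triangle of $G$, so it was indeed an edge of $F$.

\begin{lemma}\label{independence}
$\alpha(H)\le a+4$.
\end{lemma}

\begin{proof}
Let $I$ be independent in $H$, and let $S$ be the set of $i$ such that $I$ meets both $P_i$ and $Q_i$. A triple with one vertex in each of $B_1,B_2,B_3$ spans no edge of $G$ and was not deleted, so it is an edge of $H$. Therefore $|S|\le2$.

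Let $i\in S$. The triples with two vertices in $P_i$ and one in $Q_i$ are still edges, so $I$ contains exactly one vertex $p_i$ of $P_i$. Remove the vertices $p_i$, $i\in S$, from $I\cap V(F)$. The remaining set does not meet both $P_i$ and $Q_i$ for any $i$, so it contains no deleted triple. It is therefore independent in $F$, and Lemma~\ref{grid} gives
\[
|I\cap V(F)|\le4+|S|.
\]
The added edges force $|I\cap L_i|\le1$ and $I\cap R_i=\emptyset$ for each $i\in S$. By Lemma~\ref{host}, $|I\cap V(J)|\le a-|S|$. Adding the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $b=a+4\in\{6,7\}$. The hypergraph $H$ has
\[
N=2(\ell+1)m+\frac{a\ell m}{2}=\frac{b\ell+4}{2}\,m
\]
vertices. Each deleted or added triple contains exactly one vertex of $P_1\cup P_2\cup P_3$, so none is listed twice. Since $|L_i|=|Q_i|$ and $|R_i|=|W_i|-m$, the changes lower the number of edges by exactly
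\[
\sum_{i=1}^3|P_i|\,|Q_i|\,m=3(2k-3)m^3.
\]
Hence $H$ has $Em^3+O(m^2)$ edges, where, using $3k=\ell/2+2$,
\begin{equation}\label{ours}
E=\frac{(\ell+1)^3}{3}+(3k-3)+\frac{a\ell^3}{12}-3(2k-3)
=\frac{b\ell^3}{12}+\ell^2+\frac{\ell}{2}+\frac{13}{3}.
\end{equation}
Conjecture~\ref{turanconj} for $s=b+1$ would require at least $\frac4{b^2}\binom N3-o(m^3)=(E_0-o(1))m^3$ edges, where
\begin{equation}\label{theirs}
E_0=\frac{(b\ell+4)^3}{12b^2}=\frac{b\ell^3}{12}+\ell^2+\frac{4\ell}{b}+\frac{16}{3b^2}.
\end{equation}
As $b<8$, a comparison of \eqref{ours} and \eqref{theirs} shows that $E<E_0$ once $k$ is large enough. Explicitly, $(a,k)=(2,7)$ gives $N=116m$ and $6E=173420$, and $(a,k)=(3,16)$ gives $N=324m$ and $6E=2776494$. Letting $m\to\infty$ and applying Lemma~\ref{independence}, we obtain
\begin{equation}\label{numbers}
t(7)\le\frac{173420}{116^3}<\frac19,\qquad t(8)\le\frac{2776494}{324^3}<\frac4{49}.
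\end{equation}

To reach larger $s$, write $t(j+1)=4/f(j)^2$ for $j\ge2$, with $f(j)>0$. Take a disjoint union of extremal hypergraphs with independence numbers at most $i$ and $j$, whose orders are in the ratio $f(i):f(j)$. Its independence number is at most $i+j$, and its density tends to
\[
\frac{4}{f(i)^2}\Big(\frac{f(i)}{f(i)+f(j)}\Big)^3+\frac{4}{f(j)^2}\Big(\frac{f(j)}{f(i)+f(j)}\Big)^3=\frac{4}{(f(i)+f(j))^2}.
\]
Therefore
\begin{equation}\label{superadd}
f(i+j)\ge f(i)+f(j).
\end{equation}
We have $f(2)=2$ because $t(3)=1$, and \eqref{numbers} says that $f(6)>6$ and $f(7)>7$. By \eqref{superadd}, $f(j)>j$ for every $j\ge6$, as required.
\end{proof}

\section{Related problems}\label{secrelated}
\subsection{The constant in Spencer's bound}
Let $c^*$ be the best constant in \eqref{spencer} for large degrees. That is, $c^*$ is the limit, as $D\to\infty$, of the infimum of $\alpha(H)d^{1/2}/N$ over all hypergraphs $H$ whose average degree $d$ is at least $D$. Let
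\[
\gamma=\inf_{s\ge3}\,(s-1)^2t(s).
\]
By the next result, Conjecture~\ref{turanconj} is equivalent to the assertion that $c^*=\sqrt2$, or in other words that disjoint cliques are asymptotically optimal in \eqref{spencer}.

\begin{thm}\label{constant}
We have $\lim_{s\to\infty}s^2t(s)=\gamma$ and $c^*=(\gamma/2)^{1/2}$.
\end{thm}

\begin{proof}
The function $f$ is nondecreasing, so \eqref{superadd} gives $f(j)\ge\lfloor j/i\rfloor f(i)$ for $j\ge i\ge2$. Hence $f(j)/j$ tends to its supremum, which proves the first statement.

For fixed $s$ and $N\to\infty$, a hypergraph attaining $T(N,s)$ has average degree $(t(s)/2+o(1))N^2$ and independence number at most $s-1$. Thus $c^*\le(\gamma/2)^{1/2}$.

For the reverse inequality, let $H$ have $N$ vertices and average degree $d\ge1$. Taking disjoint copies of $H$ changes neither $d$ nor $\alpha(H)/N$, so we may assume that $N\ge d$. Put $r=\lceil N/d^{3/4}\rceil\le2N/d^{3/4}$, and let $m$ be a large multiple of $r$. Replace each vertex of $H$ by a linearly ordered class of $m$ vertices, and each edge by the $m^3$ triples meeting its three classes. Color the new vertices with $r$ colors, using each color equally often. Add every triple $pqp'$ in which $q$ comes before $p$ in the same class and $p'$ has the same color as $p$. The resulting hypergraph has at most $\big(\frac{Nd}{3}+\frac{N^2}{2r}\big)m^3$ edges.

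An independent set $I$ in this hypergraph meets at most $\alpha(H)$ classes. Discard the first vertex of $I$ in each of them. If two remaining vertices $p,p'$ had the same color, they would form an edge with the vertex discarded from the class of $p$. So $|I|\le\alpha(H)+r$. Letting $m\to\infty$, we get
\[
\gamma\le\frac{(\alpha(H)+r)^2}{N^2}\Big(2d+\frac{3N}{r}\Big)
\le\Big(\frac{\alpha(H)d^{1/2}}{N}+2d^{-1/4}\Big)^2\big(2+3d^{-1/4}\big).
\]
Letting $d\to\infty$ gives $c^*\ge(\gamma/2)^{1/2}$.
\end{proof}

\subsection{Construction from labeled paths}\label{secpaths}
Theorem~\ref{main} already gives $\gamma<4$. We now describe a second construction, which has a larger independence number but gives a better bound on $\gamma$. It builds on the idea of Cooper and Mubayi~\cite{cm} of using the edges of a graph as vertices and suitably ordered $3$-edge paths as edges. We make two changes. An edge that comes early at one of its ends now comes late at the other, and nine of the nodes are tied together by an affine plane.

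Let $\lambda=15/4$ and let $m$ be a large multiple of $4$. Define a multigraph $\Gamma$ with three nodes $x,x',x''$ for each point $x$ of the affine plane $\mathbb F_3^2$. Join $x$ to each of $x'$ and $x''$ by $m/2$ edges, and join $x'$ to $x''$ by $\lambda m$ edges. Each edge receives two labels, one at each end, whose sum is $\lambda$. For an edge at $x$, the label at $x$ is chosen uniformly from $[0,1]$. For an edge $x'x''$, the label at $x'$ is chosen uniformly from $[0,\lambda]$. These choices are independent, so almost surely the labels at each node are distinct. One edge \emph{precedes} another at a common node if its label there is smaller.

The hypergraph $H(\Gamma)$ has the $N=9(1+\lambda)m=42.75m$ edges of $\Gamma$ as its vertices, and it has two types of edges.
\begin{itemize}
\item A \emph{path triple} consists of an edge $e$, called its middle, an edge $g$ that precedes $e$ at one end of $e$, and an edge $h$ that precedes $e$ at the other end. Here $g\ne h$ automatically, since the two labels of every edge have the same sum.
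\item A \emph{plane triple} consists of one edge at each of $x,y,z$, where $\{x,y,z\}$ is a line of $\mathbb F_3^2$.
\end{itemize}

\begin{lemma}\label{paths}
We have $\alpha(H(\Gamma))\le22$. For large $m$, the labels can be chosen so that $H(\Gamma)$ has at most $107.23m^3$ edges, even if a path triple is counted once for each way in which it arises.
\end{lemma}

\begin{proof}
Let $I$ be independent. As $I$ contains no path triple, each $e\in I$ has an end at which no member of $I$ precedes it. This assigns distinct nodes to the members of $I$. As $I$ contains no plane triple, the points of $\mathbb F_3^2$ incident with members of $I$ contain no line, so there are at most four of them. There are $18$ other nodes, and hence $|I|\le22$.

There are $12m^3$ plane triples. At a node $x$, the expected number of labels below $u\in[0,1]$ is $um$. At $x'$ or $x''$, the expected number of labels below $u\in[0,\lambda]$ is $\varphi(u)m$, where
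\[
\varphi(u)=u+\tfrac12\max\{0,\,u-\lambda+1\}.
\]
Labels of different edges are independent, so up to an error of $O(m^2)$ the expected number of path triples is $m^3$ times
\[
9\int_0^1u\,\varphi(\lambda-u)\,du+9\int_0^\lambda\varphi(u)\varphi(\lambda-u)\,du
=9\Big(\frac\lambda2-\frac14\Big)+9\Big(\frac{\lambda^3}{6}+\frac16\Big)=95.2265625.
\]
Adding the plane triples gives the stated bound.
\end{proof}

Lemma~\ref{paths} yields
\begin{equation}\label{gamma}
\gamma\le22^2\,t(23)\le\frac{22^2\cdot6\cdot107.23}{42.75^3}<3.986.
\end{equation}
By Theorem~\ref{constant}, $t(s)<3.986/s^2$ for all large $s$.

\subsection{$K_4^{-(3)}$-free hypergraphs}
The hypergraph $H(\Gamma)$ contains large cliques. We remove them by passing to a covering graph of $\Gamma$, which does not affect the proof of Lemma~\ref{paths}.

\begin{proof}[Proof of Theorem~\ref{sparse}]
Fix labels as in Lemma~\ref{paths}, and let $A$ be the vector space over $\mathbb F_2$ with one basis vector $1_e$ for each edge $e$ of $\Gamma$. The graph $\widetilde\Gamma$ has node set $V(\Gamma)\times A$. For each edge $e=uv$ of $\Gamma$ and each $\sigma\in A$, join $(u,\sigma)$ to $(v,\sigma+1_e)$ by an edge with the same labels as $e$. The edges at $(u,\sigma)$ then correspond bijectively to the edges at $u$. For each $\sigma$, the nodes $(x,\sigma)$ with $x\in\mathbb F_3^2$ form a copy of the plane. Define the hypergraph $\widetilde H$ from $\widetilde\Gamma$ as in Section~\ref{secpaths}, taking plane triples within each copy of the plane.

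The hypergraph $\widetilde H$ has $\widetilde N=42.75m|A|$ vertices and between $12m^3|A|$ and $107.23m^3|A|$ edges. In particular, its average degree $d$ tends to infinity with $m$. The argument of Lemma~\ref{paths} gives $\alpha(\widetilde H)\le22|A|$. By \eqref{gamma},
\[
\frac{\alpha(\widetilde H)^2\,d}{\widetilde N^2}\le\frac{22^2\cdot3\cdot107.23}{42.75^3}<1.993<1.412^2.
\]

It remains to show that $\widetilde H$ is $K_4^{-(3)}$-free. Let $\Gamma^*$ be obtained from $\widetilde\Gamma$ by identifying the nine nodes in each copy of the plane. This graph is bipartite, according to the parity of the number of nonzero coordinates of $\sigma$. It also has no parallel edges. Indeed, parallel edges would have to come from the same edge $e$ of $\Gamma$, and distinct edges coming from $e$ are disjoint in $\Gamma^*$ because at most one end of $e$ lies in the plane. It follows that $\widetilde\Gamma$ is simple and bipartite as well, so every path triple is a path on four distinct nodes.

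Consider two members of a plane triple. They are disjoint in $\widetilde\Gamma$, and no edge of $\widetilde\Gamma$ meets both, since otherwise $\Gamma^*$ would contain a loop, parallel edges or a triangle. So they do not lie together in a path triple. Any two edges of $K_4^{-(3)}$ share two vertices. Hence a copy of $K_4^{-(3)}$ consists of three plane triples or of three path triples. In the first case all three come from the same line, which is impossible because $K_4^{-(3)}$ is not $3$-partite.

In the second case, suppose first that all three paths have the same middle $e$. Of the three other members of the copy, two meet $e$ at the same end. These two do not form a path with $e$, a contradiction. So two of the paths have different middles $e$ and $e'$. Let $g,h$ be their common members. If $g$ and $h$ shared a node, the one with the larger label there would be the middle of both paths. Thus $g$ and $h$ are the end edges of both paths. As $\widetilde\Gamma$ is simple and bipartite, $e,g,e',h$ is a $4$-cycle. The third path must then contain $e$ and $e'$ and have $g$ or $h$ as its middle. This is impossible, since both $g$ and $h$ precede $e$.
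\end{proof}

\section{Concluding remarks}
\begin{itemize}
\item
Our method does not reach the cases $s=4,5,6$ of Conjecture~\ref{turanconj}. The hypergraph $F$ accounts for four vertices of an independent set, and $J$ accounts for at least two more.

\item
We have not optimized the constants. By \eqref{classical}, \eqref{gamma} and Theorem~\ref{constant}, we have $2\le\gamma<3.986$ and $1\le c^*<1.412$. It would be interesting to determine $\gamma$, and to decide whether the value of $c^*$ changes when $K_4^{-(3)}$ is forbidden.

\item
Path triples alone match Tur\'an's bound for every $s\ge4$. Take a cycle on $s-1$ nodes, replace each edge by $m$ parallel edges, and give each of these the labels $u$ and $1-u$, with $u$ uniform in $[0,1]$. The resulting hypergraph has $(s-1)m$ vertices, independence number at most $s-1$, and at most $(\frac23+o(1))(s-1)m^3$ edges in expectation. So its density is at most $4/(s-1)^2+o(1)$, and the gain in \eqref{gamma} comes from the affine plane.
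\end{itemize}

\begin{thebibliography}{99}

\bibitem{aeks}
M.~Ajtai, P.~Erd\H{o}s, J.~Koml\'os, and E.~Szemer\'edi, \emph{On Tur\'an's theorem for sparse graphs}, Combinatorica \textbf{1} (1981), 313--317.

\bibitem{bhs}
I.~Bluskov, J.~de Heer, and A.~Sidorenko, \emph{Tur\'an numbers $T(n,5,3)$ and graphs without induced $5$-cycles}, J. Graph Theory (2023).

\bibitem{decaen}
D.~de Caen, \emph{Extension of a theorem of Moon and Moser on complete subgraphs}, Ars Combin. \textbf{16} (1983), 5--10.

\bibitem{cm}
J.~Cooper and D.~Mubayi, \emph{Sparse hypergraphs with low independence number}, Combinatorica \textbf{37} (2017), 31--40; arXiv:1312.0813.

\bibitem{erdos}
P.~Erd\H{o}s, \emph{On the combinatorial problems which I would most like to see solved}, Combinatorica \textbf{1} (1981), 25--42.

\bibitem{goodman}
A.~W. Goodman, \emph{On sets of acquaintances and strangers at any party}, Amer. Math. Monthly \textbf{66} (1959), 778--783.

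\bibitem{kns}
G.~Katona, T.~Nemetz, and M.~Simonovits, \emph{On a problem of Tur\'an in the theory of graphs} (in Hungarian), Mat. Lapok \textbf{15} (1964), 228--238.

\bibitem{keevash}
P.~Keevash, \emph{Hypergraph Tur\'an problems}, Surveys in Combinatorics 2011, Cambridge University Press, 2011, 83--139.

\bibitem{kostochka}
A.~V. Kostochka, \emph{A class of constructions for Tur\'an's $(3,4)$-problem}, Combinatorica \textbf{2} (1982), 187--192.

\bibitem{sidorenko}
A.~Sidorenko, \emph{What we know and what we do not know about Tur\'an numbers}, Graphs Combin. \textbf{11} (1995), 179--199.

\bibitem{spencer}
J.~Spencer, \emph{Tur\'an's theorem for $k$-graphs}, Discrete Math. \textbf{2} (1972), 183--186.

\bibitem{turan41}
P.~Tur\'an, \emph{On an extremal problem in graph theory} (in Hungarian), Mat. Fiz. Lapok \textbf{48} (1941), 436--452.

\bibitem{turan61}
P.~Tur\'an, \emph{Research problems}, Magyar Tud. Akad. Mat. Kutat\'o Int. K\"ozl. \textbf{6} (1961), 417--423.

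\end{thebibliography}

\end{document}
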